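\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{enumerate}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\db}{\overline{\partial}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Con}{\mathcal{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Envelopes and the transcendental Morse inequality]{Plurisubharmonic envelopes and Demailly's transcendental Morse inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Demailly's conjectural Morse inequality $\vol(\{\theta\})\geq\int_{M(\theta,\leq1)}\theta^{n}$ for every smooth closed real $(1,1)$-form $\theta$ on a projective manifold. It also holds on compact K\"ahler manifolds of nonnegative Kodaira dimension and on all compact K\"ahler threefolds. The proof bounds from below the contact set of a plurisubharmonic envelope.
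\end{abstract}
\maketitle

\section{Introduction}

Demailly's holomorphic Morse inequalities \cite{De85} bound the number of sections of a line bundle by a curvature integral, without assuming positivity. The integral makes sense for any closed $(1,1)$-form, and it is a long-standing problem whether it still produces positive currents when there is no line bundle.

Let $M$ be a compact connected complex manifold of dimension $n$ and let $\theta$ be a smooth closed real $(1,1)$-form. Let $M(\theta,q)$ be the set where $\theta$ is nondegenerate with exactly $q$ negative eigenvalues, and put $M(\theta,\leq1)=M(\theta,0)\cup M(\theta,1)$. Following \cite{Bo}, $\vol(\{\theta\})$ is the supremum of $\int_{M}T_{ac}^{n}$ over the closed positive currents $T$ in the Bott--Chern class of $\theta$, and is zero if there are none. Here $T_{ac}$ is the absolutely continuous part of $T$. The {\it transcendental Morse conjecture} \cite[Conjecture 10.1(i)]{BDPP} asserts that
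\begin{equation}\label{Morse}
\vol(\{\theta\})\geq\int_{M(\theta,\leq1)}\theta^{n},
\end{equation}
and that $\{\theta\}$ contains a K\"ahler current when the right side is positive.

For classes in the real N\'eron--Severi space of a projective manifold, this follows from \cite{De85} by continuity. For other classes, work has concentrated on a consequence of (\ref{Morse}), namely $\vol(\alpha-\beta)\geq\alpha^{n}-n\alpha^{n-1}\beta$ for nef classes $\alpha,\beta$. Xiao \cite{Xi} and Popovici \cite{Po} obtained the corresponding bigness criteria on K\"ahler manifolds, and Witt Nystr\"om \cite{WN} proved this numerical inequality on projective manifolds. To our knowledge, (\ref{Morse}) itself has remained open for transcendental classes even in the projective case.

Our approach goes through the envelope and its contact set,
\begin{equation*}
\vp_{\theta}=\sup\{\vp\in PSH(M,\theta)\ |\ \vp\leq0\},\qquad \Con_{\theta}=\{\vp_{\theta}=0\},
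\end{equation*}
where $\vp_{\theta}\equiv-\infty$ if there is no competitor. The relevance of $\Con_{\theta}$ to the conjecture was pointed out by Berman and Demailly \cite{BD}. Chu and Zhou \cite{CZ}, following Berman \cite{Be19}, treat the envelope as the solution of an obstacle problem. They approximate it by potentials $\vp$ whose Monge--Amp\`ere density is $e^{\vp/\ve}$, and prove estimates independent of $\ve$. Such densities concentrate on the contact set, so a lower bound for their mass would give (\ref{Morse}). This equation is not available until one knows that $\{\theta\}$ is big. We use a Bergman density, as Berman did for line bundles \cite{Be09}; with $k=1/\ve$, it resembles the densities above. The $C^{1,1}$ theorem of \cite{CZ} then converts the size of $\Con_{\theta}$ into volume.

The form $k\theta$ is the curvature of a smooth line bundle up to a bounded error (see \cite{La}), but this error makes $\db^{2}\neq0$. To detect the envelope one needs sections that are holomorphic to a precision better than every $e^{-Ck}$. We restore $\db^{2}=0$ outside a divisor and correct the sections about $k/\sqrt{\log k}$ times, each time allowing a slightly larger pole. Horn's inequality for singular values shows that all these corrections together cost asymptotically no more linear conditions than a single one. This is the main new step. Demailly \cite{De22} proposed a different way to remove the $(0,2)$-curvature, by passing to a Stein neighbourhood of the diagonal in $M\times\overline{M}$.

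\begin{theorem}\label{main}
Let $M$ be a compact K\"ahler manifold which is projective, or has Kodaira dimension $\kappa(M)\geq0$, or has dimension at most three. Then (\ref{Morse}) holds for every smooth closed real $(1,1)$-form $\theta$. If its right side is positive, then $\{\theta\}$ contains a K\"ahler current.
\end{theorem}

The analytic part does not need a K\"ahler metric. We say that $M$ satisfies {\it condition (E)} if there are a generically finite surjective holomorphic map $\pi:Y\rightarrow M$ from a compact connected complex manifold, a holomorphic vector bundle $E$ on $Y$ and a section $\sigma\not\equiv0$ of $E$ such that
\begin{equation*}
\sigma\cdot\pi^{*}\beta=0\ \text{ in }H^{2}(Y,E)\qquad\text{for all }\beta\in H^{2}(M,\Oo).
\end{equation*}

\begin{theorem}\label{contact}
Let $M$ be a compact complex manifold satisfying (E). For every smooth closed real $(1,1)$-form $\theta$,
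\begin{equation}\label{contact inequality}
\vol(\{\theta\})\ \geq\ \int_{\Con_{\theta}\cap M(\theta,0)}\theta^{n}\ \geq\ \int_{M(\theta,\leq1)}\theta^{n}.
\end{equation}
\end{theorem}

We do not prove the conjecture on all compact complex manifolds. For an arbitrary compact K\"ahler manifold we reduce it to the nonvanishing conjecture, which says that $\kappa\geq0$ unless the manifold is uniruled. In the non-K\"ahler case Theorem \ref{contact} gives a positive current, which we do not show to be a K\"ahler current.

Section 2 constructs the almost holomorphic sections. Section 3 relates them to the envelope and proves Theorem \ref{contact}. Section 4 gives examples of manifolds satisfying (E) and deduces Theorem \ref{main}.

\section{The a priori estimates}

We write $dd^{c}=\frac{\sqrt{-1}}{2\pi}\partial\db$, fix a Hermitian form $\omega$, and put $dV=\omega^{n}/n!$. Let $m_{q}$ be the function equal to $|\theta^{n}/\omega^{n}|$ on $M(\theta,q)$ and to zero elsewhere, and let $I_{q}=\int_{M}m_{q}\,dV$. Thus $\int_{M(\theta,\leq1)}\theta^{n}=n!\,(I_{0}-I_{1})$. Unmarked norms $\|\cdot\|$ are $L^{2}$ norms on $M$. The constants $C,c>0$ are independent of $k$, and $k$ is always large.

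Throughout this section we make the following assumption.
\begin{enumerate}
\item[(A)] There are a holomorphic Hermitian line bundle $A$ with a section $\sigma\not\equiv0$, and smooth Hermitian line bundles $G_{1},\dots,G_{p}$ with unitary connections and Chern forms $\gamma_{1},\dots,\gamma_{p}$, such that every $\sigma\gamma_{i}^{0,2}$ is $\db$-exact and
$\theta=\sum t_{i}\gamma_{i}+d\eta$ for some $t_{i}\in\mathbb{R}$ and some real $1$-form $\eta$.
\end{enumerate}
We normalize $|\sigma|\leq1$ and put $U=\{\sigma\neq0\}$.

Let $L_{k}=\bigotimes G_{i}^{\lfloor kt_{i}\rfloor}$, and add $-2\pi\sqrt{-1}\,k\eta$ to its connection. The curvature is $-2\pi\sqrt{-1}\,k\theta+\beta_{k}$, where $\beta_{k}$ is a combination of the $\gamma_{i}$ with bounded coefficients. By (A) there are $A$-valued $(0,1)$-forms $b_{k}$, bounded in $C^{\infty}$, with $\db b_{k}=-\sigma\beta_{k}^{0,2}$. Set
\begin{equation*}
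N=\lfloor k/\sqrt{\log k}\rfloor,\qquad L_{k,j}=L_{k}\otimes A^{j}\quad(0\leq j\leq2N+1),
\end{equation*}
using the Chern connection on $A$. Let $\db_{k}$ be the $(0,1)$-part of the connection on $L_{k,j}$. It commutes with $\sigma$, and $\db_{k}^{2}=\beta_{k}^{0,2}\wedge$. Define
\begin{equation*}
\D=\sigma\db_{k}+b_{k}\wedge\ :\ \Omega^{0,q}(M,L_{k,j})\rightarrow\Omega^{0,q+1}(M,L_{k,j+1}).
\end{equation*}
On $U$ we have $(\sigma^{-1}\D)^{2}=\beta_{k}^{0,2}+\db(b_{k}/\sigma)=0$. Hence $\D^{2}=0$ and $\D\sigma=\sigma\D$ on $M$, and $\sigma^{-1}\D$ is a holomorphic structure on $L_{k,j}|_{U}$. The word {\it holomorphic} for local sections of $L_{k,j}$ refers to this structure. Its Chern form is $k\theta+O(j+1)$ in $C^{\infty}_{loc}(U)$.

By a {\it ball in $U$} we mean a coordinate ball $B$ which is relatively compact in a larger concentric coordinate ball contained in $U$. Let $\phi$ be a potential of $\theta$ on the larger ball. Solving the $dd^{c}$-equation for the error $O(j+1)$, and absorbing a pluriharmonic function, we get a holomorphic frame $\zeta$ of $L_{k,j}$ near $\overline{B}$ with
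\begin{equation}\label{frame}
|\zeta|^{2}=e^{-k\phi-\psi},\qquad\|\psi\|_{C^{3}(B)}\leq C(j+1).
\end{equation}

\begin{proposition}\label{local Bergman}
Let $B$ be a ball in $U$. Let $\mathcal{K}_{k}(x)$ be the supremum of $|s(x)|^{2}$ over the holomorphic sections $s$ of $L_{k,2N}$ on $B$ with $\|s\|_{L^{2}(B)}\leq1$. Then $\mathcal{K}_{k}\leq Ck^{n}$ on compact subsets of $B$, and $\limsup k^{-n}\mathcal{K}_{k}\leq m_{0}$ on $B\cap M(\theta,0)$.
\end{proposition}

\begin{proof}
Choose coordinates centered at $x$ with
\begin{equation}\label{coordinates}
\omega(x)=dd^{c}|z|^{2},\qquad\theta(x)=\sum_{a}\lambda_{a}\,dd^{c}|z_{a}|^{2}.
\end{equation}
After a holomorphic change of frame, the weight in (\ref{frame}) is $k\sum\lambda_{a}|z_{a}|^{2}+O(k|z|^{3}+N|z|^{2})$. The error tends to zero on $|z|\leq R/\sqrt{k}$. The mean value inequality gives
\begin{equation*}
|s(x)|^{2}\int_{|w|\leq R}e^{-\sum\lambda_{a}|w_{a}|^{2}}dV_{0}\leq(1+o(1))\,k^{n},
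\end{equation*}
where $dV_{0}$ is $\pi^{-n}$ times Lebesgue measure. Take $R=1$ for the first claim, and let $R\rightarrow\infty$ for the second.
\end{proof}

The next proposition provides the sections from which we start.

\begin{proposition}\label{peak}
Assume $I_{0}>0$ and let $\delta>0$. There are a finite disjoint union $Q\subset U\cap M(\theta,0)$ of closures of balls in $U$, a constant $c_{0}>0$, and spaces $\mathcal{P}_{k}$ of smooth sections of $L_{k}$ supported in $Q$, such that
\begin{equation*}
\dim\mathcal{P}_{k}\geq(I_{0}-\delta)k^{n}\quad\text{and}\quad\|\D s\|\leq e^{-c_{0}k}\|s\|\ \text{ for }s\in\mathcal{P}_{k}.
\end{equation*}
\end{proposition}

\begin{proof}
Fix a small $\epsilon>0$. Let $P$ be a polynomial on $\mathbb{C}^{n}$ of degree at most $(1-2\epsilon)kr^{2}$. We claim that
\begin{equation}\label{Gauss}
\int_{|z|^{2}\geq(1-\epsilon)r^{2}}|P|^{2}e^{-k|z|^{2}}\leq Ce^{-\mu kr^{2}}\int_{|z|^{2}\leq(1-\epsilon)r^{2}}|P|^{2}e^{-k|z|^{2}},
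\end{equation}
where $\mu>0$ depends only on $\epsilon$. Monomials are orthogonal on both regions, so we may assume that $P$ is a monomial of degree $l$. For $0<y<1$, the integral of $|P|^{2}e^{-k(1-y)|z|^{2}}$ over $\mathbb{C}^{n}$ is $(1-y)^{-l-n}$ times that of $|P|^{2}e^{-k|z|^{2}}$. So the outer region carries at most the fraction $(1-y)^{-l-n}e^{-y(1-\epsilon)kr^{2}}$ of the total mass. Taking $y$ small in terms of $\epsilon$ proves (\ref{Gauss}).

Near each point of $U\cap M(\theta,0)$ there are centered coordinates and a potential of $\theta$ with $\phi=|z|^{2}+O(|z|^{3})$. For all small $r$, the ball $B=\{|z|<r\}$ satisfies
\begin{equation*}
\big|\phi-|z|^{2}\big|\leq\frac{\mu r^{2}}{4}\ \text{ on }B,\qquad\int_{B}\theta^{n}\leq(1+\epsilon)r^{2n}.
\end{equation*}
By Vitali's covering theorem, finitely many such balls with disjoint closures carry all but $\epsilon$ of the measure $m_{0}\,dV$. Let $Q$ be the union of their closures.

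On each ball take the sections $\chi P\zeta$. Here $P$ is as above, $\zeta$ is the frame (\ref{frame}) for $j=0$, and $\chi$ is a cut-off function equal to $1$ on $|z|^{2}\leq(1-\epsilon)r^{2}$. Since $\D(\chi P\zeta)=\sigma P\,\db\chi\,\zeta$, (\ref{Gauss}) gives
\begin{equation*}
\|\D(\chi P\zeta)\|^{2}\leq Ce^{-\mu kr^{2}/2}\|\chi P\zeta\|^{2}.
\end{equation*}
The dimension of this space is asymptotic to $(1-2\epsilon)^{n}k^{n}r^{2n}/n!$, which is at least $(1-2\epsilon)^{n}(1+\epsilon)^{-1}k^{n}\int_{B}m_{0}\,dV$. Let $\mathcal{P}_{k}$ be the direct sum over the balls, with $\epsilon$ small in terms of $\delta$.
\end{proof}

Let $\Box=\db_{k}\db_{k}^{*}+\db_{k}^{*}\db_{k}$ act on $\Omega^{0,1}(M,L_{k,j})$. It is elliptic, self-adjoint and nonnegative. Let $\nu_{k}$ be the maximum over $j$ of the number of its eigenvalues that are at most $k^{3/4}$. The following count is Demailly's \cite{De85} in the holomorphic case. We follow the scaling proof of Berman \cite{Be04}, which does not use integrability.

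\begin{proposition}\label{count}
$\limsup k^{-n}\nu_{k}\leq I_{1}$.
\end{proposition}

\begin{proof}
For each $k$ choose $j$ attaining the maximum, and let $\mathcal{E}_{k}$ be the span of the corresponding eigenforms. Let $g_{a}(x)$, $1\leq a\leq n$, be the components of a form $g$ in a unitary coframe at $x$. Then
\begin{equation}\label{extremal}
\nu_{k}=\int_{M}\sum_{a}\sup\big\{|g_{a}(x)|^{2}\ \big|\ g\in\mathcal{E}_{k},\ \|g\|=1\big\}\,dV(x).
\end{equation}

Fix $x$ and coordinates as in (\ref{coordinates}). Trivialize $L_{k,j}$ by radial parallel transport and put $z=w/\sqrt{k}$. The curvature is $-2\pi\sqrt{-1}\,k\theta+O(N)$ in $C^{\infty}(M)$, and $N=o(k)$. So the rescaled connection forms converge in $C^{\infty}_{loc}$ to $\frac{1}{2}\sum\lambda_{a}(w_{a}d\overline{w}_{a}-\overline{w}_{a}dw_{a})$. Hence $k^{-1}\Box$ converges to the model operator $\Box_{0}$. On the coefficient of $d\overline{w}_{a}$, $\Box_{0}$ acts as a positive constant times
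\begin{equation*}
Z_{a}Z_{a}^{*}+\sum_{c\neq a}Z_{c}^{*}Z_{c},\qquad Z_{c}=\frac{\partial}{\partial\overline{w}_{c}}+\frac{\lambda_{c}w_{c}}{2}.
\end{equation*}

If $g\in\mathcal{E}_{k}$ and $\|g\|=1$, then $\|(k^{-1}\Box)^{l}g\|\leq k^{-l/4}$ for all $l\geq0$. By interior elliptic estimates, the functions $k^{-n/2}g_{a}(w/\sqrt{k})$ are bounded in $C^{\infty}_{loc}$, uniformly in $x$. In particular the integrand in (\ref{extremal}) is at most $Ck^{n}$.

Any limit $f$ of these functions has norm at most $1$ in $L^{2}(dV_{0})$ and is annihilated by the operator above. Integration by parts with cut-off functions gives $Z_{a}^{*}f=0$ and $Z_{c}f=0$ for $c\neq a$. Therefore
\begin{equation*}
f=F\exp\Big(\frac{\lambda_{a}|w_{a}|^{2}}{2}-\sum_{c\neq a}\frac{\lambda_{c}|w_{c}|^{2}}{2}\Big),
\end{equation*}
where $F$ is holomorphic in $\overline{w}_{a}$ and in the $w_{c}$ with $c\neq a$. Such an $f\in L^{2}$ vanishes unless $\lambda_{a}<0$ and $\lambda_{c}>0$ for all $c\neq a$. In that case $|f(0)|^{2}\leq\prod_{c}|\lambda_{c}|$ by the mean value inequality. So $k^{-n}$ times the integrand in (\ref{extremal}) has upper limit at most $m_{1}(x)$, and Fatou's lemma applies.
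\end{proof}

We now improve the precision of most sections in $\mathcal{P}_{k}$ beyond every exponential rate.

\begin{proposition}\label{key}
Let $\delta$ and $Q$ be as in Proposition \ref{peak}. There are spaces $\mathcal{S}_{k}$ of smooth sections of $L_{k,2N}$ with $\dim\mathcal{S}_{k}\geq(I_{0}-I_{1}-3\delta)k^{n}$ such that, uniformly for $S\in\mathcal{S}_{k}$,
\begin{equation}\label{key estimates}
\|\D S\|\leq e^{-ck\sqrt{\log k}}\|S\|\quad\text{and}\quad\|S\|_{L^{2}(M\setminus Q)}=o(1)\|S\|.
\end{equation}
\end{proposition}

\begin{proof}
We first describe one correction. Let $j<2N$, and let $\mathcal{Z}_{j}$ be the kernel of $\D$ in $\Omega^{0,1}(M,L_{k,j})$. Put $\tau=k^{1/2}$. For $g\in\mathcal{Z}_{j}$ define
\begin{equation*}
w=(\Box+\tau)^{-1}(\sigma g),\qquad v(g)=\db_{k}^{*}w,\qquad Kg=\sigma^{2}g-\D v(g).
\end{equation*}
Here $v(g)$ is a section of $L_{k,j+1}$, and $Kg$ is a $\D$-closed form with values in $L_{k,j+2}$.

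\begin{lemma}\label{one step}
For $g\in\mathcal{Z}_{j}$ we have $\|v(g)\|\leq\|g\|$ and $\|Kg\|\leq2\|g\|$. On a subspace of $\mathcal{Z}_{j}$ of codimension at most $\nu_{k}$ we have $\|Kg\|\leq Ck^{-1/4}\|g\|$. The constant $C$ is independent of $j$.
\end{lemma}

\begin{proof}
Write $v=v(g)$ and $u=\db_{k}^{*}\db_{k}w$, so that
\begin{equation}\label{decomposition}
\sigma g=\tau w+\db_{k}v+u.
\end{equation}
Pairing with $w$ gives $\tau\|w\|^{2}+\|v\|^{2}+\|\db_{k}w\|^{2}\leq\|g\|\|w\|$. Hence
\begin{equation}\label{energy}
\tau\|w\|\leq\|g\|,\qquad\|v\|\leq\tau^{-1/2}\|g\|.
\end{equation}
The condition $\D g=0$ says that $\db_{k}(\sigma g)=-b_{k}\wedge g$. Applying $\db_{k}$ to (\ref{decomposition}), we get
\begin{equation*}
\db_{k}u+\tau\db_{k}w=-b_{k}\wedge g-\beta_{k}^{0,2}v.
\end{equation*}
Pairing this with $\db_{k}w$ and using (\ref{energy}) gives
\begin{equation*}
\|u\|^{2}+\tau\|\db_{k}w\|^{2}\leq C\|g\|\|\db_{k}w\|\leq\tau\|\db_{k}w\|^{2}+C\tau^{-1}\|g\|^{2}.
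\end{equation*}
Thus $\|u\|\leq Ck^{-1/4}\|g\|$. By (\ref{decomposition}), $Kg=\sigma(\tau w+u)-b_{k}v$, so
\begin{equation*}
\|Kg\|\leq\tau\|w\|+Ck^{-1/4}\|g\|\leq2\|g\|.
\end{equation*}
Finally, if $\sigma g$ is orthogonal to the eigenforms of $\Box$ with eigenvalue at most $k^{3/4}$, then $\tau\|w\|\leq k^{-1/4}\|g\|$. This imposes at most $\nu_{k}$ linear conditions on $g$.
\end{proof}

For $s\in\mathcal{P}_{k}$ define sections $s_{i}$ of $L_{k,2i}$ by
\begin{equation*}
s_{0}=s,\qquad s_{i+1}=\sigma^{2}s_{i}-v(\D s_{i}),\qquad0\leq i<N.
\end{equation*}
They depend linearly on $s$, and $\D s_{i+1}=K\D s_{i}$. By Lemma \ref{one step}, $\|v(\D s_{i})\|\leq2^{i}\|\D s\|$. Therefore
\begin{equation*}
\|s_{N}-\sigma^{2N}s\|\leq2^{N}e^{-c_{0}k}\|s\|,\qquad\|\sigma^{2N}s\|\geq\big(\min_{Q}|\sigma|\big)^{2N}\|s\|.
\end{equation*}
Since $N=o(k)$ and $\sigma^{2N}s$ is supported in $Q$, it follows that
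\begin{equation}\label{nondegenerate}
\|s_{N}\|\geq e^{-o(k)}\|s\|,\qquad\|s_{N}\|_{L^{2}(M\setminus Q)}=o(1)\|s_{N}\|.
\end{equation}
In particular $s\mapsto s_{N}$ is injective.

It remains to estimate $\D s_{N}$. For a linear map $T$ between finite-dimensional inner product spaces, let $\mathsf{s}_{1}(T)\geq\mathsf{s}_{2}(T)\geq\cdots$ be its singular values, extended by zeros. The product $\mathsf{s}_{1}(T)\cdots\mathsf{s}_{m}(T)$ is the norm of $\Lambda^{m}T$, so it is submultiplicative. This is Horn's inequality \cite{Ho}.

Let $K_{i}$ be the restriction of $K$ to the space $\{\D s_{i}\ |\ s\in\mathcal{P}_{k}\}$, and let $T=K_{N-1}\cdots K_{0}$. By Lemma \ref{one step} and the min-max principle,
\begin{equation*}
\mathsf{s}_{1}(K_{i})\leq2,\qquad\mathsf{s}_{\nu_{k}+1}(K_{i})\leq Ck^{-1/4}.
\end{equation*}
Take $m=\nu_{k}+\lceil\delta k^{n}\rceil$. By Proposition \ref{count}, $(m-\nu_{k})/m\geq c_{1}$ for some $c_{1}>0$. Hence
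\begin{equation*}
\mathsf{s}_{m}(T)\leq\|\Lambda^{m}T\|^{1/m}\leq\Big(2^{\nu_{k}}\big(Ck^{-1/4}\big)^{m-\nu_{k}}\Big)^{N/m}\leq k^{-c_{1}N/5}.
\end{equation*}
So there is a subspace $\mathcal{P}_{k}'\subset\mathcal{P}_{k}$ of codimension less than $m$ on which
\begin{equation}\label{superexponential}
\|\D s_{N}\|\leq k^{-c_{1}N/5}\|\D s\|\leq k^{-c_{1}N/5}\|s\|.
\end{equation}
Let $\mathcal{S}_{k}=\{s_{N}\ |\ s\in\mathcal{P}_{k}'\}$. Its dimension is as stated, by Propositions \ref{peak} and \ref{count}. Since $N\log k\sim k\sqrt{\log k}$, the estimates (\ref{key estimates}) follow from (\ref{nondegenerate}) and (\ref{superexponential}).
\end{proof}

\section{The contact set of the envelope}

We will use the following regularity theorem. In the K\"ahler case it was also proved by Tosatti \cite{To}.

\begin{theorem}[\cite{CZ}]\label{CZ}
If $\omega$ is a Hermitian form on a compact complex manifold $M$ and $f\in C^{1,1}(M)$, then $\sup\{\vp\in PSH(M,\omega)\ |\ \vp\leq f\}$ belongs to $C^{1,1}(M)$.
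\end{theorem}

It gives the first inequality in (\ref{contact inequality}) on every compact complex manifold. The argument is modelled on that of Di Nezza and Trapani \cite{DT} in the K\"ahler setting.

\begin{lemma}\label{volume}
$\vol(\{\theta\})\geq\int_{\Con_{\theta}\cap M(\theta,0)}\theta^{n}$.
\end{lemma}

\begin{proof}
We may assume that $\vp_{\theta}\not\equiv-\infty$ and that $\omega\geq\theta$, so that $\vp_{\theta}\in PSH(M,\omega)$. Take continuous functions $h_{i}$ decreasing to $\vp_{\theta}$, and smooth functions $\tilde{h}_{i}$ with $h_{i}\leq\tilde{h}_{i}\leq h_{i}+1/i$. Choose smooth $\chi_{i}$ on $\mathbb{R}$ with $\min(t,0)\leq\chi_{i}(t)\leq\min(t+1/i,0)$. Let $\vp_{i}$ be the $\omega$-plurisubharmonic envelope of $\chi_{i}(\tilde{h}_{i})$. Then
\begin{equation*}
\vp_{\theta}\leq\vp_{i}\leq\min(h_{i}+2/i,0).
\end{equation*}
So $\vp_{i}\rightarrow\vp_{\theta}$ in $L^{1}$, and $\vp_{i}=0$ on $\Con_{\theta}$.

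By Theorem \ref{CZ}, $\vp_{i}$ is $C^{1,1}$, so its Hessian vanishes almost everywhere on $\Con_{\theta}$. Hence $\omega+dd^{c}\vp_{i}\geq\mathbf{1}_{\Con_{\theta}}\omega$, and in the limit $\omega+dd^{c}\vp_{\theta}\geq\mathbf{1}_{\Con_{\theta}}\omega$. The positive current $T=\theta+dd^{c}\vp_{\theta}$ therefore satisfies $T_{ac}\geq\theta$ almost everywhere on $\Con_{\theta}$. The lemma follows.
\end{proof}

We prove the second inequality first under the assumption of Section 2.

\begin{lemma}\label{divisor case}
If $\theta$ satisfies (A), then $\int_{\Con_{\theta}}m_{0}\,dV\geq I_{0}-I_{1}$.
\end{lemma}

\begin{proof}
We may assume $I_{0}>0$. Fix $\delta>0$ and take $Q$ and $\mathcal{S}_{k}$ from Proposition \ref{key}. For a ball $B$ in $U$ and $S\in\mathcal{S}_{k}$, let $S^{B}$ be the orthogonal projection of $S|_{B}$ onto the holomorphic $L^{2}$ sections on $B$. In the frame (\ref{frame}) the weight is $O(k)$. So the unweighted $L^{2}$ estimate for $\db$ on a ball, together with (\ref{key estimates}), gives
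\begin{equation}\label{projection}
\|S-S^{B}\|_{L^{2}(B)}\leq e^{Ck}\|\D S\|\leq e^{-c'k\sqrt{\log k}}\|S\|,
\end{equation}
where $c'>0$. Also $\|S^{B}\|_{L^{2}(B)}\leq\|S\|$.

For each component of $Q$ fix a slightly larger ball $B$ in $U$. On that component define
\begin{equation*}
\rho_{k}(x)=\sup\big\{|S^{B}(x)|^{2}\ \big|\ S\in\mathcal{S}_{k},\ \|S\|\leq1\big\}=\sum_{i}|S_{i}^{B}(x)|^{2},
\end{equation*}
where $S_{i}$ is an orthonormal basis of $\mathcal{S}_{k}$. By (\ref{key estimates}) and (\ref{projection}),
\begin{equation}\label{mass}
\int_{Q}\rho_{k}\,dV\geq(1-o(1))\dim\mathcal{S}_{k}.
\end{equation}
By Proposition \ref{local Bergman}, $\rho_{k}\leq Ck^{n}$ and $\limsup k^{-n}\rho_{k}\leq m_{0}$ on $Q$.

We claim that if $x\in Q$ and $\rho_{k}(x)\geq1$ for infinitely many $k$, then $x\in\Con_{\theta}$. Along this subsequence choose $S_{k}\in\mathcal{S}_{k}$ with $\|S_{k}\|=1$ and $|S_{k}^{B}(x)|\geq1$. On every ball $B'$ in $U$ set
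\begin{equation*}
u=\limsup_{k}\frac{1}{k}\log|S_{k}^{B'}|^{2}.
\end{equation*}
Apply (\ref{projection}) to two balls $B',B''$, and Proposition \ref{local Bergman} to small balls in their intersection. This shows that $S_{k}^{B'}-S_{k}^{B''}$ decays pointwise faster than every exponential. So $u$ is a well-defined function on $U$. By Proposition \ref{local Bergman}, $u\leq0$, and by construction $u(x)=0$.

Write $S_{k}^{B'}=f_{k}\zeta$ as in (\ref{frame}). Since $N=o(k)$, we have $u+\phi=\limsup\frac{1}{k}\log|f_{k}|^{2}$. This is the upper limit of a sequence of plurisubharmonic functions which is locally uniformly bounded above. As $U$ is connected and $u(x)=0$, the upper semicontinuous regularization $u^{*}$ is $\theta$-plurisubharmonic on $U$. It is nonpositive, so it extends across the divisor $M\setminus U$. Thus $\vp_{\theta}(x)\geq u^{*}(x)=0$, which proves the claim.

Consequently $k^{-n}\rho_{k}\rightarrow0$ on $Q\setminus\Con_{\theta}$. By (\ref{mass}) and Fatou's lemma,
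\begin{equation*}
I_{0}-I_{1}-3\delta\leq\int_{Q\cap\Con_{\theta}}m_{0}\,dV.
\end{equation*}
Now let $\delta\rightarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contact}]
By Lemma \ref{volume}, only the second inequality remains. For a real $(1,1)$-form $\vartheta$ on a manifold of dimension $d$, let $[\vartheta]_{q}$ be the density equal to $|\vartheta^{d}|$ where $\vartheta$ is nondegenerate of index $q$, and to zero elsewhere. It depends continuously on the value of $\vartheta$. We must show that
\begin{equation}\label{goal}
\int_{\Con_{\theta}}[\theta]_{0}\geq\int_{M}\big([\theta]_{0}-[\theta]_{1}\big).
\end{equation}

Let $\pi:Y\rightarrow M$, $E$ and $\sigma$ be as in (E), and put $\vartheta=\pi^{*}\theta$. Outside a proper analytic subset $Z\subset M$, the map $\pi$ is an unramified covering. The maximum of $\vp_{\vartheta}$ over the fibers is $\theta$-plurisubharmonic, or $-\infty$, on $M\setminus Z$. It is nonpositive, so it extends to $M$. Hence $\pi(\Con_{\vartheta})\setminus Z\subset\Con_{\theta}$. Dividing by the degree of $\pi$, we see that it suffices to prove (\ref{goal}) for $\vartheta$ on $Y$.

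Let $E$ have rank $r+1$, and let $p:X\rightarrow Y$ be the bundle of hyperplanes in $E$. Let $\xi$ be a Chern form of $A=\Oo_{X}(1)$ which is positive on the fibers, and put
\begin{equation*}
\vartheta_{t}=p^{*}\vartheta+t\xi,\qquad t>0.
\end{equation*}
Choose Chern forms $\gamma_{i}$ of smooth line bundles on $M$ whose classes span $H^{2}(M,\mathbb{R})$. The forms $\gamma_{i}^{0,2}$ are $\db$-closed, so by (E) the forms $\sigma\,\pi^{*}\gamma_{i}^{0,2}$ are $\db$-exact. Apply the quotient map $p^{*}E\rightarrow A$. It follows that $\vartheta_{t}$ satisfies (A) on $X$, with the image of $\sigma$ and with the Chern forms $p^{*}\pi^{*}\gamma_{i}$ and $\xi$. By Lemma \ref{divisor case}, (\ref{goal}) holds for $\vartheta_{t}$.

Split $TX$ into the vertical bundle and its $\xi$-orthogonal complement. In this splitting $\vartheta_{t}$ is block diagonal. Its vertical block is $t\xi>0$ and its horizontal block is $p^{*}\vartheta+O(t)$. Hence, uniformly on $X$ as $t\rightarrow0$,
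\begin{equation*}
[\vartheta_{t}]_{q}=\binom{n+r}{r}t^{r}\big(p^{*}[\vartheta]_{q}\wedge\xi^{r}+o(1)\big).
\end{equation*}
Since $\xi^{r}$ has integral $1$ on each fiber, we obtain
\begin{equation}\label{push}
\int_{p(\Con_{\vartheta_{t}})}[\vartheta]_{0}\geq\int_{Y}\big([\vartheta]_{0}-[\vartheta]_{1}\big)-o(1).
\end{equation}

Fix a Hermitian form $\omega_{Y}$ on $Y$ and finitely many local trivializations of $p$ with relatively compact domains. There is a constant $C$ such that $\xi\leq C\omega_{Y}$ on all their horizontal slices. The maximum of $\vp_{\vartheta_{t}}$ over the fibers of $p$ is upper semicontinuous, so it is $(\vartheta+Ct\omega_{Y})$-plurisubharmonic or $-\infty$. Therefore
\begin{equation*}
p(\Con_{\vartheta_{t}})\subset\Con_{\vartheta+Ct\omega_{Y}},
\end{equation*}
where the envelope of a non-closed form is defined in the same way. As $t\downarrow0$, these envelopes decrease to a nonpositive function which is $\vartheta$-plurisubharmonic or $-\infty$. So the sets on the right decrease to a subset of $\Con_{\vartheta}$. Letting $t\rightarrow0$ in (\ref{push}) proves (\ref{goal}) for $\vartheta$.
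\end{proof}

\section{Examples}

In this section we verify condition (E). It is trivial when $H^{2}(M,\Oo)=0$, so we assume $n\geq2$.

\subsection{Projective manifolds}
Let $M$ be projective. By Serre's vanishing theorem there is a very ample line bundle $E$ with $H^{2}(M,E)=0$. Then (E) holds with $Y=M$ and any nonzero section of $E$. Passing to a projective modification shows that (E) also holds for Moishezon manifolds.

\subsection{K\"ahler manifolds}
A K\"ahler manifold need not contain any divisor. Here the bundle $E$ comes from the hard Lefschetz theorem.

\begin{proposition}\label{Kodaira}
A compact K\"ahler manifold with $\kappa(M)\geq0$ satisfies (E).
\end{proposition}

\begin{proof}
Take a nonzero section $s$ of $K_{M}^{m}$. Let $Y$ be a projective desingularization of an irreducible component of $\{y\in K_{M}\ |\ y^{m}=s\}$. Then $Y$ is compact K\"ahler and generically finite over $M$. The tautological section of $\pi^{*}K_{M}$ gives a holomorphic $n$-form $\Omega\not\equiv0$ on $Y$.

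A K\"ahler class $[\omega_{Y}]\in H^{1}(Y,\Omega_{Y}^{1})$ defines an extension $0\rightarrow\Oo\rightarrow E_{0}\rightarrow T_{Y}\rightarrow0$. Put $E=K_{Y}\otimes E_{0}$. Since $K_{Y}\otimes T_{Y}\cong\Omega_{Y}^{n-1}$, we have an exact sequence
\begin{equation*}
H^{1}(Y,\Omega_{Y}^{n-1})\rightarrow H^{2}(Y,K_{Y})\rightarrow H^{2}(Y,E).
\end{equation*}
Up to a nonzero constant, the first map is multiplication by $[\omega_{Y}]$. It is surjective, because $[\omega_{Y}]^{2}:H^{n-2,0}(Y)\rightarrow H^{n,2}(Y)$ is an isomorphism by the hard Lefschetz theorem. So the second map is zero. The image $\sigma$ of $\Omega$ in $H^{0}(Y,E)$ therefore annihilates $H^{2}(Y,\Oo)$.
\end{proof}

Every compact K\"ahler manifold has a rational quotient $M\dashrightarrow Z$ \cite{Ca, GHS}. Its general fibers are rationally connected, and $Z$ is a compact K\"ahler manifold which is not uniruled (possibly a point). All holomorphic $2$-forms on $M$ are pulled back from $Z$.

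\begin{lemma}\label{quotient}
If $Z$ satisfies (E), then so does $M$.
\end{lemma}

\begin{proof}
Let $M'\rightarrow M$ be a K\"ahler modification on which the map to $Z$ is holomorphic. By Hodge symmetry, $H^{2}(Z,\Oo)\rightarrow H^{2}(M',\Oo)$ is surjective. Let $Y\rightarrow Z$, $E$ and $\sigma$ be as in (E). Let $Y'$ be a desingularization of a component of $M'\times_{Z}Y$ which dominates $M'$. Then $Y'$ is generically finite over $M$ and maps onto $Y$. The pullbacks of $E$ and $\sigma$ to $Y'$ have the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Projective manifolds, and K\"ahler manifolds with $\kappa\geq0$, satisfy (E) as shown above. A non-uniruled compact K\"ahler manifold of dimension at most three has $\kappa\geq0$. This is classical in dimension at most two, and is proved in \cite{DP, HP} in dimension three. By Proposition \ref{Kodaira} and Lemma \ref{quotient}, every compact K\"ahler manifold of dimension at most three satisfies (E).

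In all three cases, (\ref{Morse}) follows from Theorem \ref{contact}. On a compact K\"ahler manifold, a class of positive volume contains a K\"ahler current \cite[Theorem 4.7]{Bo}. This gives the last assertion.
\end{proof}

The same proof applies to every compact K\"ahler manifold whose rational quotient is projective or has $\kappa\geq0$. In particular, the nonvanishing conjecture implies the transcendental Morse conjecture on all compact K\"ahler manifolds.

\end{document}
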